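\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conventions}[theorem]{Conventions}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bT}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
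\newcommand{\G}{\mathcal G}
\newcommand{\Ell}{\mathcal E\ell\ell}
\newcommand{\id}{\mathrm{id}}

\title{Existence and uniqueness of\\ equivariant elliptic cohomology theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spong compared two loop space models of torus-equivariant elliptic cohomology with Grojnowski's theory of a complex elliptic curve, in one case only on equivariantly formal spaces. We show that comparisons of this kind are forced by a short list of axioms, over any Noetherian ring and for all compact Lie groups. Every elliptic cohomology theory has an equivariant refinement, and the refinement is unique up to unique isomorphism. Neither an $E_\infty$-structure nor Landweber exactness is needed.

This decides the existence and uniqueness conjecture of Ginzburg, Kapranov and Vasserot, for an integral form of their axioms. It holds for Landweber exact curves, while for general curves both existence and uniqueness can fail.
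\end{abstract}

\section{Introduction}

Equivariant elliptic cohomology has been constructed many times. Grojnowski \cite{Gro} obtained a theory over a complex elliptic curve by gluing the Borel cohomology rings of fixed point sets. Kitchloo \cite{Ki} and Rezk \cite{Re} proposed constructions from single and double loop spaces, and there are now also rational \cite{Gre}, de Rham \cite{BT} and algebro-geometric models (\cite{ST}, \cite{BK}). Integral theories were built by Lurie \cite{Lu} and by Gepner and Meier \cite{GM} from oriented elliptic curves over $E_\infty$-rings. Linskens, Meier and Neugebauer \cite{LMN} study the classification of equivariant theories in that spectral setting. Li \cite{Li} has proved a Landweber exact functor theorem for abelian groups, with applications to elliptic curves.

A new model has usually needed a new comparison theorem. Our starting point is the thesis of Spong \cite{Sp}, which treats a torus $T$ and a complex curve (see also \cite{Sp2}). There the double loop model $\Ell_{T,t}$ is identified with Grojnowski's theory $\G_{T,t}$ on finite $T$-CW complexes. The single loop model $\F_{T,q}$ and its twisted version ${}^k\F_{T,q}$ are compared with Grojnowski's theory on equivariantly formal complexes. That restriction comes from Rosu's Chern character \cite{Ro}, which is at first only an isomorphism of formal completions and has to be shown to converge (see Theorem 3.2 in \cite{Ga}).

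Ginzburg, Kapranov and Vasserot expected all such comparisons to be automatic. In Section 1.6 of \cite{GKV} they gave a list of axioms, and conjectured that every elliptic curve carries a unique theory satisfying them, natural in the curve. Ganter \cite{Ga} explained how these properties determine the theory locally over $\C$. We prove that the whole equivariant theory, over any base, is determined by its nonequivariant part, and that every nonequivariant theory occurs.

Here are the main results. The terms used in them are defined in Definitions \ref{def:ell}, \ref{def:torus} and \ref{def:full}. The base is an arbitrary Noetherian ring, and morphisms may change the base.

\begin{theorem}[Theorem \ref{thm:torus}]
Restriction to the trivial group is an equivalence from the category of torus-equivariant elliptic cohomology theories to the category of elliptic cohomology theories.
\end{theorem}

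\begin{theorem}[Theorem \ref{thm:full}]
The same holds for elliptic cohomology theories which are equivariant for all compact Lie groups.
\end{theorem}

\begin{theorem}[Corollary \ref{cor:landweber}, Examples \ref{ex:none} and \ref{ex:two}]
A Landweber exact elliptic curve carries exactly one equivariant elliptic cohomology theory, up to unique isomorphism, and this theory is natural in the curve. A curve over $\mathbb F_2$ carries none. There is a curve over a Noetherian ring which carries two nonisomorphic theories.
\end{theorem}

Every curve over a $\Q$-algebra is Landweber exact, so the comparison theorems of \cite{Sp} follow, with no formality hypothesis.

\begin{theorem}[Corollary \ref{cor:spong}]
Let $q=e^{2\pi i\tau}$. On all finite $T$-CW complexes there are isomorphisms of cohomology theories
\[
\Ell^*_{T,t}\cong\G^*_{T,t},\qquad
\F^*_{T,q}\cong(\sigma_{T,\tau})_*\G^*_{T,\tau},\qquad
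{}^k\F^*_{T,q}\cong(\sigma_{T,\tau})_*\G^*_{T,\tau}\otimes\mathcal L^k_q .
\]
The first two are the only multiplicative isomorphisms compatible with all homomorphisms of tori.
\end{theorem}

Our axioms are adapted from those of \cite{GKV}, and they differ in the following ways.
\begin{itemize}
\item We take as axioms the properties (1.7.2) and (1.7.3) of \cite{GKV}, which appear there as consequences of the induction axiom.
\item We omit their K\"unneth formula, which has no Tor terms and so fails integrally for Moore spaces. We neither assume nor construct their Eilenberg--Moore spectral sequence.
\item We prescribe the scheme $E_G$ and the coefficients only for products of unitary groups. For other groups they are an output of the theorem. Over $\C$ the points of $E_G$ are the expected ones (Proposition \ref{prop:complex}).
\end{itemize}
Like theirs, our theories are functors on homotopy categories. We do not address the stronger form of the conjecture which asks for sheaves of spectra.

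The proof for tori avoids questions of convergence. The axioms determine the completed stalks of a theory, and they also determine its value on a complex with a single orbit type. We show that the cohomology of any finite complex embeds in that of finitely many complexes of the second kind. Two theories thus give two coherent subsheaves of one sheaf with the same completed stalks, and so they coincide. For existence we build this subsheaf by formal gluing. The tools are the pro-module method of Atiyah and Segal \cite{AS} and an easy case of Artin's formal gluing \cite{Ar}. A related description by adelic descent, in characteristic zero, is due to Tomasini \cite{To}. We reach nonabelian groups by descent along flag manifolds, as Hopkins, Kuhn and Ravenel \cite{HKR} do for Borel cohomology.

\begin{conventions}
Base rings are commutative and Noetherian, subgroups are closed, and $\bT=U(1)$. A \emph{finite $G$-complex} is a pointed $G$-space with the equivariant homotopy type of a finite pointed $G$-CW complex. All cohomology is reduced. Statements about isotropy groups, including freeness, refer to the complement of the basepoint in a CW model. By \cite{Il}, the space $Y_+$ is a finite $G$-complex for each compact smooth $G$-manifold $Y$. Hence finite complexes are closed under smash products and restriction along homomorphisms.

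Points of schemes need not be closed. For a coherent sheaf $M$ we write $M^\wedge_x=M_x\otimes\hO_x$. Equality of sections, equality of coherent subsheaves and exactness can all be tested on these completed stalks. A graded sheaf is called coherent if it is coherent in each degree.
\end{conventions}

\section{Background}

This section fixes notation for the schemes attached to tori, states the axioms, and collects what we need about Borel-equivariant cohomology. Throughout, $E$ is an elliptic curve over a ring $R$.

\subsection{Elliptic curves and tori}

\begin{notation}
For a compact abelian Lie group $H$ with character group $\hat H$, put $E_H=\Hom(\hat H,E)$. A homomorphism $\phi$ induces a morphism $E_\phi$. For a subgroup $H$ of a torus $T$, the morphism $p_H:E_T\to E_{T/H}$ has kernel $E_H$. It is flat, because in suitable bases it is a projection followed by multiplications by nonzero integers. The zero section of $E_T$ is $E_1$.
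\end{notation}

\begin{definition}
A point $x\in E_T$ defines a homomorphism $\hat T\to E(\kappa(x))$. Let $T(x)\subset T$ be the annihilator of its kernel. For $H\subset T$ and $\phi:T'\to T$, Pontryagin duality gives
\begin{equation}\label{eq:Tx}
x\in E_H\iff T(x)\subset H,\qquad\qquad T(E_\phi(x'))=\phi(T'(x')).
\end{equation}
\end{definition}

\begin{remark}\label{rem:flat}
Let $\Lambda_T$ be the ring of functions on the completion of $E_T$ along $E_1$, and let $I=I_T$ be its augmentation ideal. The zero section of $E$ lies in an affine open set. Indeed, the discriminant trivialises the restriction of the ample bundle $\cO_E(12\cdot 0)$ to the zero section, and this trivialisation lifts to a global section. It follows that $\Lambda_T$ is Noetherian and that there is a flat morphism
\[
\iota:\Spec\Lambda_T\longrightarrow E_T,
\]
natural in $T$. The maximal ideals of $\Lambda_T$ correspond to the closed points $x\in E_1$, and the completed local rings there are the $\hO_x$.

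For $x\in E_H$, the morphism $p_H$ induces a ring map $\Lambda_{T/H}\to\hO_x$. This map and $\Lambda_{T/H}\to\Lambda_T$ are flat modulo each power of $I_{T/H}$, since $p_H$ is flat. They are therefore flat, by Theorem 22.3 of \cite{Ma}.
\end{remark}

\begin{lemma}[Formal gluing]\label{lem:glue}
Let $N$ be a coherent sheaf on $E_T$. Let $M^\circ$ be a coherent subsheaf of its restriction to $E_T\setminus E_1$, and let $L\subset\iota^*N$ be a submodule which agrees with $\iota^*M^\circ$ away from $\iota^{-1}E_1$. Then there is a coherent subsheaf $M\subset N$ which extends $M^\circ$ and satisfies $\iota^*M=L$.
\end{lemma}

\begin{proof}
Let $j$ be the inclusion of $E_T\setminus E_1$, and let $M'$ be the kernel of $N\to j_*(j^*N/M^\circ)$. This is a coherent extension of $M^\circ$. By flat base change $\iota^*M'$ contains $L$, and $\iota^*M'/L$ is the $I$-power torsion submodule of $\iota^*N/L$. It is killed by some $I^k$, so it is a quotient of $\iota^*M'/I^k\iota^*M'$. Regarded as a sheaf supported on $E_1$, it is thus a quotient of $M'$. Let $M$ be the kernel of $M'\to\iota^*M'/L$. Then $\iota^*M=L$, since $\iota$ is flat.
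\end{proof}

\subsection{The axioms}

\begin{definition}
Let $Z$ be a Noetherian scheme. A \emph{$G$-cohomology theory on $Z$} is a sequence of contravariant homotopy functors $F^i$, $i\in\Z$, from finite $G$-complexes to coherent sheaves on $Z$. The functors are exact on cofibre sequences and have natural suspension isomorphisms. They also have natural products
\[
F^i(X)\otimes_{\cO_Z}F^j(X')\longrightarrow F^{i+j}(X\wedge X')
\]
which are associative, graded commutative, unital and compatible with suspension. Maps of theories preserve all of this structure. We often omit the degree.
\end{definition}

By the five lemma, a map of theories is an isomorphism on $X$ if it is one on $G/H_+$ for each isotropy group $H$ of $X$. We call this \emph{checking on orbits}.

\begin{definition}\label{def:ell}
A nonequivariant cohomology theory $h$ on $\Spec R$ is \emph{weakly periodic} if its coefficient ring $h^*=h^*(S^0)$ is even, $h^0=R$, and $h^2\otimes_Rh^{-2}\to R$ is an isomorphism. An \emph{elliptic cohomology theory} for $E$ is a weakly periodic theory $h$ with an isomorphism of $R$-algebras
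\[
\eta:\Lambda_\bT\longrightarrow\varprojlim_n h^0(\CP^n_+)
\]
which is an isomorphism of formal groups.
\end{definition}

Every elliptic spectrum in the sense of \cite{AHS} with Noetherian $\pi_0$ gives such a theory.

\begin{definition}\label{def:torus}
A \emph{torus-equivariant elliptic cohomology theory} for $E$ consists of a $T$-cohomology theory $F_T$ on $E_T$ for each torus $T$, and a \emph{change of groups map}
\[
F_T(X)\longrightarrow (E_\phi)_*F_{T'}(X)
\]
for each homomorphism $\phi:T'\to T$. These are $\cO_{E_T}$-linear and natural in $X$. They preserve suspension, products and units, and they are functorial in $\phi$. We require the following.
\begin{enumerate}
\item[(A1)] The theory $h=F_1$ is weakly periodic.
\item[(A2)] For $H\subset T$, the canonical map $\cO_{E_T}\otimes_Rh^*\to F^*_T(T/H_+)$ induces an isomorphism $\cO_{E_H}\otimes_Rh^*\cong F_T^*(T/H_+)$.
\item[(A3)] For the scalar action of $\bT$ on $S^3\subset\C^2$, the unit $\cO_E\to F^0_\bT(S^3_+)$ is surjective.
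\end{enumerate}
A \emph{morphism} $(R,E,F)\to(R',E',F')$ consists of a ring map $R\to R'$, an isomorphism $E'\cong E\times_RR'$, and linear maps $F_T\to u_*F'_T$ preserving all the structure, where $u:E'_T\to E_T$ is the projection. Morphisms of elliptic cohomology theories are defined in the same way, and must respect $\eta$. An isomorphism of theories \emph{for $E$} covers the identity of $R$ and of $E$.
\end{definition}

\begin{lemma}\label{lem:change}
Suppose that $F$ satisfies \textup{(A1)} and \textup{(A2)}, and let $H\subset T$.
\begin{enumerate}
\item[(a)] If $H$ acts trivially on $X$, then $p_H^*F_{T/H}(X)\to F_T(X)$ is an isomorphism.
\item[(b)] If $H$ acts freely on $X$, then the support of $F_T(X)$ is finite over $E_{T/H}$, and the map $F_{T/H}(X/H)\to(p_H)_*F_T(X)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
We check both parts on orbits $T/K$. In (a) the functor $p_H^*$ is exact, and $E_K$ is the inverse image of $E_{K/H}$. In (b) we have $K\cap H=1$, so $p_H$ maps $E_K$ isomorphically onto $E_{KH/H}$. This proves the claim about supports, and $(p_H)_*$ is exact on coherent sheaves with such supports.
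\end{proof}

\begin{remark}[The underlying theory]\label{rem:eta}
By Lemma \ref{lem:change}(b), the sheaf $F^0_\bT(S^{2n+1}_+)$, which is supported on the zero section, has ring of sections $h^0(\CP^n_+)$. The units therefore define a map of augmented $R$-algebras
\[
\eta:\Lambda_\bT\longrightarrow\varprojlim_n h^0(\CP^n_+).
\]
Both rings are complete, and their associated graded rings are symmetric algebras on invertible modules. By (A3) the map between these modules is surjective, so $\eta$ is an isomorphism. Naturality for the two projections and the multiplication $\bT^2\to\bT$ shows that $\eta$ respects the formal group structures. Thus $F\mapsto(F_1,\eta)$ is a functor to elliptic cohomology theories.
\end{remark}

\subsection{Borel-equivariant cohomology}

Let $(h,\eta)$ be an elliptic cohomology theory for $E$. Since $h^*$ is even, we may choose a complex orientation of $h$.

\begin{definition}
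Choose an isomorphism $T\cong\bT^r$, and let $S_nT$ be the free $T$-manifold $(S^{2n-1})^r$. Put
\[
h^*_T(X)=\varprojlim_n h^*(S_nT_+\wedge_TX).
\]
For $\phi:T'\to T$ and $m$ large there is a $\phi$-equivariant map $S_nT'\to S_mT$, unique up to homotopy. So $h_T$ is independent of the choice and has functorial change of groups maps. Because $\eta$ is an isomorphism of formal groups, it identifies $h_T^*(S^0)$ with $\Lambda_T\otimes_Rh^*$, naturally in $T$.
\end{definition}

\begin{proposition}\label{prop:borel}
The functor $h_T$ is a $T$-cohomology theory on $\Spec\Lambda_T$, and
\[
h^*_T(T/H_+)=\iota^*\cO_{E_H}\otimes_Rh^*.
\]
Given $X$ and $k$, the kernel of $h_T(X)\to h_T(S_nT_+\wedge X)$ lies in $I^kh_T(X)$ for all large $n$.
\end{proposition}

\begin{proof}
Consider towers of $\Lambda_T$-modules in which each term is killed by a power of $I$. Call such a tower \emph{adic} if it is pro-isomorphic to $\{M/I^kM\}_k$ for a finitely generated module $M$, which is then its limit. The functor $M\mapsto\{M/I^kM\}$ is fully faithful on finitely generated modules, and it is exact by the Artin--Rees lemma. So kernels and cokernels of maps of adic towers are adic.

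An extension $P$ of adic towers is also adic. Indeed, $\varprojlim^1$ vanishes on adic towers, so $M=\varprojlim P$ is an extension of finitely generated modules, and $\{M/I^kM\}\to P$ is a pro-isomorphism by the five lemma. Hence, in a long exact sequence of towers, if two terms out of every three are adic then all are, and the limit sequence is exact.

The towers $\{h^i(S_nT_+\wedge_TX)\}_n$ are adic for $X=S^0$, by the calculation of the cohomology of projective spaces. Let $\chi_1,\dots,\chi_s$ be a basis of the characters of $T/H$. Then $T/H$ is the product of the unit circles in the representations $\chi_j$. The Gysin sequences of these circles show that the towers are adic for $X=T/H_+$. Induction on cells extends this to all $X$, which proves exactness and finite generation.

The ring $h^*_{T/H}(S^0)$ is the graded power series ring over $h^*$ on the Euler classes $e(\chi_j)$. By Remark \ref{rem:flat} these classes remain a regular sequence in $h_T^*(S^0)$, where they generate the ideal of $\iota^{-1}E_H$. The Gysin sequences now give the value on $T/H_+$.

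Finally, since the tower of $X$ is adic, the map $h_T(X)\to h_T(X)/I^k$ factors through $h(S_nT_+\wedge_TX)$ for large $n$. By periodicity one $n$ serves for all degrees. The projection to $h(S_nT_+\wedge_TX)$ factors in turn through $h_T(S_nT_+\wedge X)$, by way of the diagonal of $S_nT$.
\end{proof}

Checking on orbits gives the following.

\begin{corollary}[Change of groups and localisation]\label{cor:borel}\leavevmode
\begin{enumerate}
\item[(a)] If $H$ acts trivially on $X$, then $h_{T/H}(X)\otimes_{\Lambda_{T/H}}\Lambda_T\cong h_T(X)$.
\item[(b)] If $T$ acts freely on $X$, then $h(X/T)\cong h_T(X)$, and this module is killed by a power of $I$.
\item[(c)] The map $h_T(X)\to h_T(X^H)$ is an isomorphism away from the closed sets $\iota^{-1}E_K$, where $K$ runs over the isotropy groups of $X$ not containing $H$.
\end{enumerate}
\end{corollary}

\section{Elliptic cohomology and formal germs}

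In this section we fix an elliptic cohomology theory $(h,\eta)$ and construct a torus-equivariant refinement $\E=\E(h)$. We first write down its completed stalks. A section will be a family of elements of these stalks subject to an algebraicity condition. This makes functoriality easy, and the main task is to prove that there are enough sections.

\subsection{The germ at a point}

\begin{definition}
For $x\in E_T$ and a finite $T$-complex $X$, put
\[
B_x(X)=h_{T/T(x)}(X^{T(x)})\otimes_{\Lambda_{T/T(x)}}\hO_x .
\]
\end{definition}

\begin{remark}\label{rem:B}
By Remark \ref{rem:flat}, this is a $T$-cohomology theory on $\Spec\hO_x$. For $x\in E_1$ it is $h_T(X)\otimes_{\Lambda_T}\hO_x$. Proposition \ref{prop:borel} and \eqref{eq:Tx} give
\begin{equation}\label{eq:Borbit}
B^*_x(T/H_+)=(\cO_{E_H})^\wedge_x\otimes_Rh^*.
\end{equation}
Let $\phi:T'\to T$ and $x=E_\phi(x')$. By \eqref{eq:Tx} we have $X^{T(x)}=X^{T'(x')}$, and $\phi$ induces $T'/T'(x')\to T/T(x)$. We obtain functorial change of groups maps $B_x(X)\to B_{x'}(X)$. If $H$ acts trivially on $X$, then checking on orbits shows that
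\begin{equation}\label{eq:Binfl}
B_{p_H(x)}(X)\otimes_{\hO_{p_H(x)}}\hO_x\cong B_x(X).
\end{equation}
\end{remark}

\begin{definition}
For $H\subset T$ and $n\ge1$, let
\[
P_{H,n}X=S_n(T/H)_+\wedge X^H .
\]
This is a free $T/H$-complex with a natural $T$-map to $X$. By Corollary \ref{cor:borel}(b) we may regard $h_{T/H}(P_{H,n}X)$ as a coherent sheaf on $E_{T/H}$ supported on the zero section. Define
\[
N_{H,n}(X)=p_H^*\,h_{T/H}(P_{H,n}X).
\]
\end{definition}

\begin{remark}
The functor $N_{H,n}$ is a $T$-cohomology theory on $E_T$ supported on $E_H$. Its products use the diagonal of $S_n(T/H)$. There are natural isomorphisms
\begin{equation}\label{eq:N}
N_{H,n}(X)^\wedge_x\cong B_x(P_{H,n}X),\qquad\iota^*N_{H,n}(X)\cong h_T(P_{H,n}X).
\end{equation}
The first is \eqref{eq:Binfl} if $x\in E_H$, and both of its sides vanish otherwise. The second is Corollary \ref{cor:borel}(a), and it induces the first when $x\in E_1$. Restriction along $P_{H,n}X\to X$ thus gives maps of cohomology theories
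\[
r_x:B_x(X)\longrightarrow N_{H,n}(X)^\wedge_x,\qquad r:h_T(X)\longrightarrow\iota^*N_{H,n}(X).
\]
\end{remark}

\subsection{Construction of the sheaf $\E_T(X)$ over $E_T$}

\begin{definition}
Let $V\subset E_T$ be open. A family $(s_x)\in\prod_{x\in V}B^i_x(X)$ is \emph{algebraic} if for every $H$ and $n$ there is a section of $N^i_{H,n}(X)$ over $V$ whose germ at each $x\in V$ is $r_x(s_x)$. Such a section is unique, so the algebraic families form a sheaf of $\cO_{E_T}$-modules. We denote it by $\E^i_T(X)$.
\end{definition}

\begin{lemma}\label{lem:structure}
Algebraic families are preserved by pullback along equivariant maps, by suspension and products, by change of groups, and by morphisms of elliptic cohomology theories. The unit is algebraic.
\end{lemma}

\begin{proof}
The claims about pullback, suspension, products and the unit hold because $r_x$ is a map of cohomology theories.

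Let $\phi:T'\to T$, let $H'\subset T'$ and $n$ be given, and put $H=\phi(H')$. Choose an equivariant map $S_n(T'/H')\to S_m(T/H)$. It induces a map $P_{H',n}X\to P_{H,m}X$ over $X$, and hence a map $E_\phi^*N_{H,m}(X)\to N_{H',n}(X)$. On completed stalks this is the map given by Remark \ref{rem:B}. So the condition indexed by $(H,m)$ for a family implies the condition indexed by $(H',n)$ for its image. The case $\phi=\id$ also shows that $\E_T$ does not depend on the choices made in defining $S_n(T/H)$.

A morphism $h\to h'$ induces maps of Borel theories. Since $T(u(x'))=T(x')$, it induces maps $B_{u(x')}\to B'_{x'}$ and $u^*N_{H,n}\to N'_{H,n}$, and these commute with the maps $r_x$.
\end{proof}

\subsection{A local description}

\begin{definition}
A finite set $\cS$ of subgroups of $T$ is \emph{adapted} to a finite $T$-CW complex $X$ if it is closed under intersection and contains $T$ and the isotropy groups of $X$. We write $N_{\cS,n}(X)=\bigoplus_{H\in\cS}N_{H,n}(X)$.
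\end{definition}

\begin{proposition}\label{prop:key}
Let $\cS$ be adapted to $X$, and consider the maps $r_x:B_x(X)\to N_{\cS,n}(X)^\wedge_x$.
\begin{enumerate}
\item[(a)] For each $n$ there is a coherent subsheaf $M_{\cS,n}(X)\subset N_{\cS,n}(X)$ whose completed stalk at every $x\in E_T$ is the image of $r_x$.
\item[(b)] For all large $n$, the map $r_x$ is injective for every $x\in E_T$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the size of $\cS$, for all $T$ and $X$ at once. The smallest member $H_0$ of $\cS$ acts trivially on $X$. By \eqref{eq:Binfl}, the sheaf $N_{\cS,n}(X)$ and the maps $r_x$ are obtained from those for $T/H_0$ by flat base change along $p_{H_0}$. We may therefore assume that $1\in\cS$.

For $H\in\cS$ with $H\neq1$, put
\[
\cS_H=\{K\in\cS\mid K\supset H\},\qquad V_H=E_T\setminus\bigcup_{K\in\cS\setminus\cS_H}E_K .
\]
The union of the open sets $V_H$ is $E_T\setminus E_1$. Indeed, a point $x\notin E_1$ lies in $V_H$ when $H$ is the smallest member of $\cS$ containing $T(x)$. The set $\cS_H$ is adapted to $X^H$ and is smaller than $\cS$, so the proposition holds for $X^H$ and $\cS_H$. (If $\cS$ has one element there are no such $H$, and what follows needs no induction hypothesis.)

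If $x\in V_H$, then every member of $\cS$ containing $T(x)$ contains $H$. Hence $B_x(X)=B_x(X^H)$. Moreover $N_{\cS,n}(X)=N_{\cS_H,n}(X^H)$ over $V_H$, as the remaining summands vanish there.

(a) The subsheaves $M_{\cS_H,n}(X^H)|_{V_H}$ have the required completed stalks. They therefore agree on overlaps, and define a coherent subsheaf $M^\circ$ of $N_{\cS,n}(X)$ over $E_T\setminus E_1$. Let $L$ be the image of $r:h_T(X)\to\iota^*N_{\cS,n}(X)$.

The submodule $\iota^*M_{\cS_H,n}(X^H)$ is the image of $h_T(X^H)$ in $\iota^*N_{\cS_H,n}(X^H)$, because the two have the same completion at every maximal ideal of $\Lambda_T$. By Corollary \ref{cor:borel}(c), the map $h_T(X)\to h_T(X^H)$ is an isomorphism over $\iota^{-1}V_H$. Thus $L$ and $\iota^*M^\circ$ agree over each $\iota^{-1}V_H$. Let $M$ be the subsheaf given by Lemma \ref{lem:glue}. For $x\in E_1$ we have $M^\wedge_x=L\otimes_{\Lambda_T}\hO_x$, which is the image of $r_x$ by flatness.

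(b) Take $n$ so large that (b) holds for all the pairs $X^H,\cS_H$. Then $r_x$ is injective for $x\notin E_1$. Also each map $h_T(X^H)\to\iota^*N_{\cS_H,n}(X^H)$ is injective, since it is injective after completion at every maximal ideal. So the kernel of
\[
r:h_T(X)\longrightarrow\iota^*N_{\cS,n}(X)
\]
vanishes over each $\iota^{-1}V_H$. It therefore lies in the $I$-power torsion submodule $\Gamma\subset h_T(X)$.

By the Artin--Rees lemma there is a $k$ with $\Gamma\cap I^kh_T(X)=0$, and this $k$ does not depend on $n$. The component of $r$ indexed by $1\in\cS$ is $h_T(X)\to h_T(S_nT_+\wedge X)$. By Proposition \ref{prop:borel} its kernel lies in $I^kh_T(X)$ for large $n$. For such $n$ the map $r$ is injective, and by flatness so is $r_x$ for $x\in E_1$.
\end{proof}

\begin{theorem}\label{thm:coherent}
The sheaf $\E_T(X)$ is coherent, and $s\mapsto s_x$ induces an isomorphism $\E_T(X)^\wedge_x\cong B_x(X)$ for every $x\in E_T$.
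\end{theorem}

\begin{proof}
We may take $X$ to be a $T$-CW complex. Choose $\cS$ and $n$ as in Proposition \ref{prop:key}(b). By the definition of an algebraic family there is an injective map $\E_T(X)\to M_{\cS,n}(X)$, and it suffices to prove that it is surjective.

A local section $\sigma$ of $M_{\cS,n}(X)$ has germs $r_x(s_x)$ for a unique family $(s_x)$. Given $H$ and $m$, choose an adapted set $\cS'\supset\cS\cup\{H\}$ and an integer $n'\ge n,m$. The restriction map $M_{\cS',n'}(X)\to M_{\cS,n}(X)$ is an isomorphism, because the completed stalks of both sheaves are identified with $B_x(X)$. So $\sigma$ lifts to $M_{\cS',n'}(X)$. The image of the lift in $N_{H,m}(X)$ has germs $r_x(s_x)$. Hence $(s_x)$ is algebraic.
\end{proof}

\subsection{The value of $\E_T$ on an orbit}

\begin{proposition}\label{prop:exist}
The functors $\E_T$ form a torus-equivariant elliptic cohomology theory $\E(h)$, functorial in $h$, whose underlying theory is $(h,\eta)$.
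\end{proposition}

\begin{proof}
Lemma \ref{lem:structure} provides the structure maps, and the identities between them hold because they hold for the $B_x$. Exactness follows from Theorem \ref{thm:coherent}. For the trivial group $N_{1,n}=h$, so $\E_1=h$. The map $\cO_{E_T}\otimes h^*\to\E^*_T(T/H_+)$ is given on completed stalks by \eqref{eq:Borbit}, which proves (A2).

Now let $X$ be free. The isomorphism of Lemma \ref{lem:change}(b) from $h(X/T)$ to the sections of $\E_T(X)$ is given at $x\in E_1$ by
\[
h(X/T)\cong h_T(X)\longrightarrow h_T(X)\otimes_{\Lambda_T}\hO_x .
\]
It is therefore $\Lambda_T$-linear. For $X=S^{2n+1}_+$ this says that the map constructed in Remark \ref{rem:eta} is the given map $\eta$. In particular (A3) holds.
\end{proof}

\section{Comparison theorems}

We now show that every torus-equivariant theory is of the form $\E(h)$. We then ask which curves carry a theory, and apply the answer to the loop space models.

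\subsection{The character map}

Let $F$ be a torus-equivariant elliptic cohomology theory with underlying theory $(h,\eta)$. The next lemma is an integral version of the description of stalks in Sections 2.2 and 3.1 of \cite{Ga}.

\begin{lemma}\label{lem:theta}
There are isomorphisms of cohomology theories
\[
c:\iota^*F_T(X)\longrightarrow h_T(X),\qquad\theta_x:F_T(X)^\wedge_x\longrightarrow B_x(X),
\]
which commute with change of groups and are natural in $F$. For $x\in E_1$ the map $\theta_x$ is induced by $c$.
\end{lemma}

\begin{proof}
The sheaf $F_T(S_nT_+\wedge X)$ is supported on $E_1$, so Lemma \ref{lem:change}(b) gives maps
\[
\iota^*F_T(X)\longrightarrow\iota^*F_T(S_nT_+\wedge X)\cong h(S_nT_+\wedge_TX).
\]
Let $c$ be their limit. It preserves products and suspension. Functoriality of $F$, applied to the maps $S_nT'\to S_mT$, shows that $c$ commutes with change of groups. For $T=\bT$ and $X=S^0$ it is $\eta$ in degree zero. Applying change of groups along a basis of $\hat T$, we find that $c$ is $\Lambda_T\otimes h^*$-linear for every $T$. On an orbit it is then a unital linear map between two copies of the same quotient of $\Lambda_T\otimes h^*$. So $c$ is an isomorphism.

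Put $A=T(x)$, and define $\theta_x$ to be the composite
\[
F_T(X)^\wedge_x\longrightarrow F_T(X^A)^\wedge_x\cong\iota^*F_{T/A}(X^A)\otimes_{\Lambda_{T/A}}\hO_x\xrightarrow{\ c\otimes1\ }B_x(X),
\]
where the middle isomorphism is Lemma \ref{lem:change}(a). The isotropy groups $K$ of $X/X^A$ do not contain $A$, so $x\notin E_K$. By (A2) the first map is therefore an isomorphism as well. Each of the three maps is natural in $F$, and commutes with change of groups by \eqref{eq:Tx}.
\end{proof}

\begin{theorem}\label{thm:torus}
The functor $F\mapsto(F_1,\eta)$ is an equivalence from torus-equivariant elliptic cohomology theories to elliptic cohomology theories, with inverse $h\mapsto\E(h)$.
\end{theorem}

\begin{proof}
Let $s$ be a local section of $F_T(X)$. We claim that the family $(\theta_x(s))$ is algebraic. Lemma \ref{lem:change}(a) and the map $c$ for $T/H$ give an isomorphism of coherent sheaves
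\[
F_T(P_{H,n}X)\cong p_H^*F_{T/H}(P_{H,n}X)\cong N_{H,n}(X).
\]
Its completed stalk at $x\in E_H$ is $\theta_x$, since $\theta$ commutes with change of groups along $T\to T/H$ and $p_H(x)$ lies on the zero section. At other points both sides vanish. So the restriction of $s$ to $P_{H,n}X$ gives a section of $N_{H,n}(X)$ with germs $r_x(\theta_x(s))$, as required.

We obtain a map of theories $\theta:F\to\E(F_1)$. It is an isomorphism on completed stalks by Lemma \ref{lem:theta} and Theorem \ref{thm:coherent}, and hence an isomorphism. It is natural in $F$ and is the identity for the trivial group. Together with Proposition \ref{prop:exist}, this proves the theorem.
\end{proof}

\subsection{Curves which carry a theory}

The curve $E$ is \emph{Landweber exact} if its formal group is. This holds if $R$ is a $\Q$-algebra, or if $\Spec R$ is flat over the moduli stack of elliptic curves.

\begin{corollary}\label{cor:landweber}
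A Landweber exact curve $E$ carries a torus-equivariant elliptic cohomology theory $F$. If $F'$ is any such theory for a base change of $E$, then exactly one morphism $F\to F'$ covers the base change. In particular, $F$ is unique up to unique isomorphism and is natural in $E$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:torus} we need only the nonequivariant statement, which is standard. Let $\omega=I_\bT/I_\bT^2$, placed in degree $-2$, and let $R^*=\bigoplus_{k\in\Z}\omega^k$. A coordinate on the formal group gives a graded formal group law over $R^*$. By Landweber's theorem \cite{La}, the functor $MU^*(X)\otimes_{MU^*}R^*$ is a cohomology theory, and it is elliptic for $E$.

Let $(h',\eta')$ be a theory for a base change of $E$. The map $\eta'$ determines a map $R^*\to h'^*$, and carries the coordinate to a complex orientation of $h'$. Multiplicative maps from $MU^*(-)$ to $h'$ correspond to complex orientations (\cite{Ad}, Part II). So there is exactly one morphism compatible with $\eta'$. If the base change is the identity, this morphism is an isomorphism on coefficients, and hence an isomorphism.
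\end{proof}

For general curves, neither existence nor uniqueness holds.

\begin{example}\label{ex:none}
A curve over $\mathbb F_2$ carries no theory. Suppose that $h$ were an elliptic cohomology theory for it. The coefficient groups are finite, so a representing spectrum receives no phantom maps, and is therefore a homotopy commutative ring spectrum. By a theorem of W\"urgler \cite{Wu}, a homotopy commutative ring spectrum in which $2=0$ is a sum of Eilenberg--Mac Lane spectra. Hence $h^{\mathrm{odd}}(\mathbb{RP}^\infty)\ne0$. On the other hand, Proposition \ref{prop:borel} for $\{\pm1\}\subset\bT$ shows that $h^*(\mathbb{RP}^\infty)$ is even.
\end{example}

\begin{example}\label{ex:two}
Let $k$ be the Landweber exact theory of the curve $y^2=x^3+ax+b$ over $R_0=\Z[\frac16,a,b,\Delta^{-1}]$. Let $V$ be the Smith--Toda complex $V(1)$ at the prime $5$ (see \cite{Tod}), with cells in dimensions $0,1,9,10$. Then $k_*(V)=k_*/(5,v_1)\ne0$ is generated by the bottom cell, and $k^*(V)$ is the same module shifted by $10$. Restriction to the bottom cell is a $k$-linear stable operation
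\[
Q:k^*(X\wedge V)\longrightarrow k^*(X).
\]
It vanishes for $X=S^0$, because the source is torsion and the target is torsion free. It does not vanish when $X$ is a suspension of the Spanier--Whitehead dual of $V$. Indeed, it sends the class of the evaluation map to the generator of $k_0(V)$.

For $\epsilon\in\{0,1\}$, let $z$ act on $J^*(X)=k^*(X\wedge V)\oplus k^*(X)$ by $z(\alpha,\beta)=(0,\epsilon Q\alpha)$. Form the square-zero extension
\[
h_\epsilon^*(X)=k^*(X)[z]\oplus J^*(X).
\]
Since $Q$ vanishes on $S^0$, both theories have the same Noetherian ring $R=h^0_\epsilon(S^0)$. Both receive a multiplicative map from $k$, so both are elliptic cohomology theories for the base change of the curve to $R$. The $z$-power torsion of $h_\epsilon^*(X)$ is $J^*(X)$. It is killed by $z$ for all $X$ when $\epsilon=0$, but not when $\epsilon=1$. Thus $\E(h_0)$ and $\E(h_1)$ are nonisomorphic theories for the same curve.
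\end{example}

\subsection{Grojnowski's theory and the loop space models}

We use the notation of \cite{Sp}. The theories $\G_{T,t}$ and $\Ell_{T,t}$ belong to the curve $\C/(\Z t_1+\Z t_2)$, and the index $\tau$ stands for $t=(\tau,1)$. The theories $\F_{T,q}$ and ${}^k\F_{T,q}$ belong to $\C^\times/q^\Z$. The isomorphism $\sigma_{T,\tau}$ is induced by $z\mapsto e^{2\pi iz}$, and $\mathcal L_q^k$ is the Looijenga line bundle. By GAGA we may treat coherent holomorphic sheaves on $E_T$ as algebraic sheaves. We regard a $\Z/2\Z$-graded theory as a periodic $\Z$-graded one.

\begin{remark}\label{rem:quoted}
We quote two facts from \cite{Sp}. Both hold for all finite $T$-CW complexes, and neither uses the Chern character.
\begin{enumerate}
\item[(i)] The functors $\G_{T,t}$, $\Ell_{T,t}$ and $\F_{T,q}$ are cohomology theories with values in coherent sheaves of algebras. Near a closed point $a$, the first two are naturally isomorphic to the translate by $a$ of $H^*_T(X^{T(a)};\C)\otimes_{H^*_T}\cO$. The third is naturally isomorphic to the translate by $a$ of $K^*_T(X^{T(a)})\otimes_{K_T}\cO$. Here $\cO$ is the sheaf of holomorphic functions near the identity (Sections 2.5, 3.5, 3.7, 4.4 and 4.5).
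\item[(ii)] There is a natural isomorphism ${}^k\F_{T,q}\cong\F_{T,q}\otimes\mathcal L^k_q$ (Section 5.2).
\end{enumerate}
\end{remark}

\begin{lemma}
As $T$ varies, each of $\G_{T,t}$, $\Ell_{T,t}$ and $\F_{T,q}$ is a torus-equivariant elliptic cohomology theory.
\end{lemma}

\begin{proof}
External products come from the algebra structure on the cohomology of $X\times X'$. Their properties can be checked on stalks using (i).

Let $\phi:T'\to T$. If $a=E_\phi(a')$, then $X^{T(a)}=X^{T'(a')}$, so restriction in Borel cohomology defines a map between the patches of Grojnowski's sheaves at $a$ and $a'$. The gluing maps are composed of restrictions to fixed subspaces, changes of groups along quotient maps, and translations. Each of these commutes with restriction along $\phi$, so the local maps glue.

The sheaf $\F_{T,q}(X)$ is obtained by restricting to a fibre and taking lattice invariants in the inverse limit of the sheaves $K^*_{\bT\times T}(Y)\otimes\cO$. The limit may be taken over all finite $\bT\times T$-complexes $Y$ mapping to the loop space $LX$, since each such map factors up to homotopy through a finite subcomplex of a CW model. A $\bT\times T'$-map $Y'\to LX$ factors canonically through the finite complex $Y=T\times_{T'}Y'$. Restriction from $Y$ to $Y'$ gives a map of inverse limits, functorial in $\phi$. It respects the lattice actions, because a cocharacter $m$ of $T'$ acts on $LX$ as $\phi\circ m$ does. This defines the change of groups maps for $\F$. The same construction with double loops and Borel cohomology defines them for $\Ell$.

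Axiom (A1) is clear. By (i), axiom (A2) follows from $H_T^*(T/H)=H^*(BH)$ and $K_T(T/H)=R(H)$. Axiom (A3) follows from $H^*_\bT(S^3)=\C[c]/(c^2)$ and $K_\bT(S^3)=\Z[u^{\pm1}]/(u-1)^2$.
\end{proof}

\begin{corollary}\label{cor:spong}
There are unique isomorphisms of torus-equivariant elliptic cohomology theories
\[
\Ell^*_{T,t}\cong\G^*_{T,t},\qquad\F^*_{T,q}\cong(\sigma_{T,\tau})_*\G^*_{T,\tau}.
\]
Moreover ${}^k\F^*_{T,q}\cong(\sigma_{T,\tau})_*\G^*_{T,\tau}\otimes\mathcal L^k_q$ on all finite $T$-CW complexes.
\end{corollary}

\begin{proof}
Apply Corollary \ref{cor:landweber} with $R=\C$, and then Remark \ref{rem:quoted}(ii).
\end{proof}

Each of these isomorphisms carries one periodicity unit to a constant multiple of the other. It is therefore an isomorphism of $\Z/2\Z$-graded theories once the units are normalised to agree. For $\F$ the constant is the factor $2\pi i$ in the exponential map.

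\section{Compact Lie groups}

In this section we extend a torus-equivariant theory $F$ to all compact Lie groups. We calculate $F$ on flag manifolds, descend to unitary groups, and then treat an arbitrary group by embedding it in a unitary group.

\begin{notation}
The letters $U,U'$ denote finite products of unitary groups. Write $T_U$ for the diagonal torus, $W_U$ for the Weyl group, and $E_U=E_{T_U}/W_U$. This is a product of symmetric powers of $E$, and $\pi:E_{T_U}\to E_U$ is finite locally free of degree $|W_U|$ (\cite{De}, Section 6.3).

A homomorphism $\psi:U\to U'$ is \emph{diagonal} if $\psi(T_U)\subset T_{U'}$. Such a homomorphism induces a morphism $E_U\to E_{U'}$, since homomorphisms $T_U\to T_{U'}$ which are conjugate in $U'$ differ by an element of $W_{U'}$.
\end{notation}

\begin{definition}\label{def:full}
An \emph{equivariant elliptic cohomology theory} for $E$ consists of a functor $G\mapsto E_G$ from compact Lie groups to separated $R$-schemes of finite type, a $G$-cohomology theory $F_G$ on each $E_G$, and functorial change of groups maps. On tori these data are required to be as in Definition \ref{def:torus}. We also require the following.
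\begin{enumerate}
\item[(G1)] We have $F^0_G(S^0)=\cO_{E_G}$, and $E_\phi$ is finite when $\phi$ is injective.
\item[(G2)] If the kernel of $\phi:G'\to G$ acts freely on $X$, then $F_G(G_+\wedge_{G'}X)\to(E_\phi)_*F_{G'}(X)$ is an isomorphism.
\item[(G3)] The morphism $E_{T_U}\to E_U$ is the quotient $\pi$ by $W_U$, and $\pi^*F_U(X)\to F_{T_U}(X)$ is an isomorphism for every finite $U$-complex $X$.
\end{enumerate}
Morphisms are defined as before, and now include natural maps $E'_G\to E_G$ extending those for tori.
\end{definition}

Axiom (G2) combines (1.6.4) and (1.7.3) of \cite{GKV}. Axiom (G3) is the splitting principle, which is a case of their (1.6.3).

\subsection{Flag manifolds}

\begin{lemma}\label{lem:thom}\leavevmode
\begin{enumerate}
\item[(a)] Let $\xi$ be a complex $T$-vector bundle on a compact $T$-manifold $Y$. If $F_T(Y_+)$ is even, then so is the cohomology $F_T(Y^\xi)$ of the Thom space.
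\item[(b)] Let $Y$ be a product of partial flag manifolds of complex representations of $T$. Then $F_T(Y_+)$ is even, $F^0_T(Y_+)$ is locally free of rank $\chi(Y)$, and the product map $F_T^0(Y_+)\otimes F_T(X)\to F_T(Y_+\wedge X)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The $T(x)$-fixed set of $Y^\xi$ is the Thom space of the complex $T/T(x)$-bundle $\xi^{T(x)}$. The Thom isomorphism in Borel cohomology and periodicity therefore give a class in $B_x^0(Y^\xi)$, multiplication by which is an isomorphism
\[
B_x(Y_+\wedge X)\cong B_x(Y^\xi\wedge X).
\]
By Lemma \ref{lem:theta} this proves (a). It also shows that for a complex representation $V$ the sheaf $F_T(S^V)$ is even, $F^0_T(S^V)$ is a line bundle, and $F^0_T(S^V)\otimes F_T(X)\cong F_T(S^V\wedge X)$.

In (b), the manifold $Y$ is built by attaching $\chi(Y)$ discs of complex representations, namely the Schubert cells. The resulting long exact sequences break up into short exact sequences of locally free sheaves. The claims follow by induction on the cells.
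\end{proof}

The next formula appears in Section 1.9 of \cite{GKV} as a consequence of the axioms for all groups. We need to derive it from the axioms for tori alone.

\begin{proposition}\label{prop:flag}
Let $T=T_U$, and let $\rho:T'\to T$ be a homomorphism of tori. Let $T\times T'$ act on $U$ by $(t,t')u=tu\rho(t')^{-1}$. Put $Z=E_T\times_{E_U}E_{T'}\subset E_{T\times T'}$, and let $p':E_{T\times T'}\to E_{T'}$ be the projection. For each finite $T'$-complex $X$, pullback along $U_+\wedge X\to X$ induces an isomorphism
\[
p'^*F_{T'}(X)\otimes\cO_Z\cong F_{T\times T'}(U_+\wedge X).
\]
\end{proposition}

\begin{proof}
We first show that the unit $\cO\to F^0_{T\times T'}(U_+)$ is surjective. View $U$ as a group of block diagonal $r\times r$ matrices, and let $Y_k$ be the manifold of their first $k$ rows. Then $Y_0$ is a point, $Y_r=U$, and $Y_{k+1}$ is the sphere bundle of an equivariant complex vector bundle on $Y_k$. The last $r-k$ circle factors of $T$ act trivially on $Y_k$. The first $k$ act freely, with quotient a product of flag manifolds. So $F_{T\times T'}((Y_k)_+)$ is even, by Lemmas \ref{lem:change} and \ref{lem:thom}(b). By Lemma \ref{lem:thom}(a), restriction from $Y_k$ to $Y_{k+1}$ is surjective in degree zero.

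Thus $F^0_{T\times T'}(U_+)=\cO_{Z'}$ for a closed subscheme $Z'$. Since $p'_*\cO_{Z'}=F^0_{T'}((T\backslash U)_+)$, the scheme $Z'$ is finite locally free of degree $|W_U|$ over $E_{T'}$. The same is true of $Z$, so to prove $Z'=Z$ it suffices to prove $Z'\subset Z$.

By change of groups along $\id\times\rho$, it is enough to treat $T'=T$ and $\rho=\id$. Let $N$ be the normaliser of $T$. Every isotropy group of a point of $T\backslash U$ outside $T\backslash N$ lies in the kernel of a root $\alpha$. So the restriction map
\[
F_T^0((T\backslash U)_+)\longrightarrow F_T^0((T\backslash N)_+)
\]
is an isomorphism away from the effective Cartier divisors $E_{\ker\alpha}$. Its source is locally free, so it is injective. By Lemma \ref{lem:change}(b), the sheaf $\cO_{Z'}$ therefore embeds in $F^0_{T\times T}(N_+)$. By (A2), the latter is the sum of the structure sheaves of the graphs of the elements of $W_U$. These graphs lie in $Z$, and hence $Z'\subset Z$.

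The map in the statement is now the product map
\[
p'^*F_{T'}(X)\otimes F^0_{T\times T'}(U_+)\longrightarrow F_{T\times T'}(U_+\wedge X).
\]
Both sides have support finite over $E_{T'}$. The direct image of this map along $p'$ is the isomorphism of Lemma \ref{lem:thom}(b) for $Y=T\backslash U$.
\end{proof}

\subsection{Construction of the sheaf $F_U(X)$ over $E_U$}

\begin{definition}\label{def:FU}
Let $T=T_U$, and let $X$ be a finite $U$-complex. Let $X_k=U^{k+1}_+\wedge_UX$, with $T^{k+1}$ acting on the left. For $0\le i\le k$, define $d_i:X_k\to X$ by $d_i[u_0,\dots,u_k,x]=u_ix$. This map is equivariant for the $i$th projection $T^{k+1}\to T$.

Normalising $u_i=1$ puts us in the situation of Proposition \ref{prop:flag}, for the group $U^k$ and the diagonal $T\to T^k$. Hence $F_{T^{k+1}}(X_k)$ is a sheaf on the $(k+1)$-fold fibre power of $E_T$ over $E_U$, and $d_i^*$ identifies it with the pullback of $F_T(X)$ along the $i$th projection. The case $k=1$ gives a descent datum on $F_T(X)$, and the case $k=2$ gives the cocycle condition. Define $F_U(X)\subset\pi_*F_T(X)$ to be the subsheaf on which $d_0^*=d_1^*$.
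\end{definition}

\begin{remark}\label{rem:FU}
By faithfully flat descent, $F_U(X)$ is coherent and $\pi^*F_U(X)=F_T(X)$. In particular $F_U$ is exact and $F_U^*(S^0)=\cO_{E_U}\otimes h^*$. The condition $d_0^*=d_1^*$ is preserved by suspension, products and morphisms of theories. It is also preserved by change of groups along a diagonal homomorphism, since such a homomorphism induces a map of the spaces $X_1$ commuting with $d_0$ and $d_1$. So the $F_U$ are cohomology theories, functorial for diagonal homomorphisms. If $U$ is a torus, we recover the given theory.
\end{remark}

\begin{lemma}\label{lem:induction}\leavevmode
\begin{enumerate}
\item[(a)] For a finite $T_U$-complex $X$, the map $F_U(U_+\wedge_{T_U}X)\to\pi_*F_{T_U}(X)$ is an isomorphism.
\item[(b)] Let $X$ be a finite $U\times U'$-complex on which $U'$ acts freely, and let $p:E_{U\times U'}\to E_U$ be the projection. Then the support of $F_{U\times U'}(X)$ is finite over $E_U$, and $F_U(X/U')\to p_*F_{U\times U'}(X)$ is an isomorphism.
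\end{enumerate}
\end{lemma}

\begin{proof}
Write $T=T_U$.

(a) Put $Y=U_+\wedge_TX$. Let $Q=U_+\wedge X$, with the action of $T^2$ from Proposition \ref{prop:flag}. Consider the $T^2$-map $Q\to Y_1$ given by $(u,x)\mapsto[u,1,[1,x]]$. Its composite with $d_0$ is the quotient map $Q\to Y$, and its composite with $d_1$ is $Q\to X\subset Y$. Since $d_0^*=d_1^*$ on $F_U(Y)$, the composite
\[
F_T(Y)=\pi^*F_U(Y)\longrightarrow\pi^*\pi_*F_T(X)\longrightarrow(p_0)_*F_{T^2}(Q)
\]
is pullback along the quotient map, where $p_0$ is the first projection. This is an isomorphism by Lemma \ref{lem:change}(b). The second arrow is an isomorphism by Proposition \ref{prop:flag} and flat base change. So the first arrow is an isomorphism, and (a) follows because $\pi$ is faithfully flat.

(b) The pullback of $F_{U\times U'}(X)$ to $E_{T\times U'}$ is $F_{T\times U'}(X)$, as one sees after pulling back further to $E_{T\times T_{U'}}$. By flat base change along $\pi$ we may therefore assume $U=T$.

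We check on orbits $(T\times U')/H$, where $H\cap U'=1$. Such an $H$ maps isomorphically onto a subgroup $\bar H\subset T$. It is therefore abelian, and after conjugation it lies in $T\times T_{U'}$. By (a), the cohomology of the orbit is the direct image of $\cO_{E_H}\otimes h^*$. Its support is finite over $E_T$, and its direct image on $E_T$ is $\cO_{E_{\bar H}}\otimes h^*=F_T(T/\bar H_+)$. We conclude as in Lemma \ref{lem:change}(b).
\end{proof}

\subsection{Arbitrary groups}

\begin{lemma}\label{lem:inner}
Let $F$ be an equivariant elliptic cohomology theory, and let $X$ be a finite $G$-complex. Define $X_1=G^2_+\wedge_GX$ and $d_0,d_1$ as above. For a local section $s$ of $F_G(X)$, the sections $d_0^*s$ and $d_1^*s$ of $F_{G^2}(X_1)$ agree where both are defined. Moreover, conjugation $c_g$ by $g\in G$ induces the identity of $E_G$, and the $c_g$-equivariant map $g:X\to X$ induces the identity of $F_G(X)$.
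\end{lemma}

\begin{proof}
Let $\Delta:G\to G^2$ be the diagonal. By (G2), the map $j(x)=[1,1,x]$ identifies $F_{G^2}(X_1)$ with $(E_\Delta)_*F_G(X)$. Since $d_0j=d_1j=\id$, the first claim follows.

The map $j_g(x)=[1,g,x]$ is equivariant for $(\id,c_g)$. For $X=S^0$ it induces a map of algebras $(E_\Delta)_*\cO\to(E_{(\id,c_g)})_*\cO$, so $E_{(\id,c_g)}$ factors through the finite morphism $E_\Delta$. Composing with the two projections gives $E_{c_g}=\id$. For the last claim, apply $j_g^*$ to the first.
\end{proof}

\begin{theorem}\label{thm:full}
Restriction to tori is an equivalence from equivariant elliptic cohomology theories to torus-equivariant ones. Hence Theorem \ref{thm:torus}, Corollary \ref{cor:landweber} and Examples \ref{ex:none} and \ref{ex:two} hold for equivariant elliptic cohomology theories.
\end{theorem}

\begin{proof}
\emph{Construction.} Let $F$ be torus-equivariant, and extend it to the groups $U$ by Definition \ref{def:FU}. For an embedding $\rho:G\to U$, put
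\[
E_\rho=\Spec_{E_U}F_U^0(U/G_+),\qquad F_\rho(X)=F_U(U_+\wedge_GX).
\]
The maps $U_+\wedge_G(X\wedge X')\to(U_+\wedge_GX)\wedge(U_+\wedge_GX')$ define products, and these make $F_\rho$ a $G$-cohomology theory on $E_\rho$.

A \emph{square} from $\rho$ to an embedding $\rho':G'\to U'$ is a pair of homomorphisms $\phi:G\to G'$ and $\psi:U\to U'$, with $\psi$ diagonal and $\psi\rho=\rho'\phi$. By Remark \ref{rem:FU}, the pair $(E_\rho,F_\rho)$ is functorial for squares. For any homomorphism $\sigma:G\to U'$, the projection from the embedding $(\rho,\sigma)$ to $\rho$ is a square. It induces an isomorphism, by Lemma \ref{lem:induction}(b) applied to $(U\times U')_+\wedge_GX$.

To an arbitrary homomorphism $\phi:G\to G'$ we now assign the morphism defined by the projections
\begin{equation}\label{eq:zigzag}
\rho\xleftarrow{\ \cong\ }(\rho,\rho'\phi)\longrightarrow\rho'.
\end{equation}
This respects composition, as one sees from the projections of $(\rho,\rho'\phi,\rho''\phi'\phi)$. If $\phi$ is part of a square $(\phi,\psi)$, then $(\id,\psi):U\to U\times U'$ gives a section of the left arrow. So in that case \eqref{eq:zigzag} is the morphism induced by the square. In particular identities are preserved.

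Choose an embedding for each $G$. For the groups $U$ take the identity, and for other tori take an isomorphism onto some $\bT^r$. We obtain functors $E_G$ and $F_G$ which extend the given ones and satisfy (G3). If $\phi$ is injective, we may use $\rho=\rho'\phi$. Then both schemes are finite over $E_{U'}$, which gives (G1).

For (G2), let $\phi:G'\to G$, and choose embeddings $\rho:G\to U$ and $\rho':G'\to U'$. Embed $G'$ in $U\times U'$ by $(\rho\phi,\rho')$. If $\ker\phi$ acts freely on $X$, then $U'$ acts freely on $(U\times U')_+\wedge_{G'}X$, with quotient $U_+\wedge_G(G_+\wedge_{G'}X)$. By Lemma \ref{lem:induction}(b), the map in (G2) becomes an isomorphism after direct image along the finite morphism $E_G\to E_U$. So it is an isomorphism. The whole construction is functorial in $F$.

\emph{Uniqueness.} Let $F'$ be any equivariant elliptic cohomology theory, with schemes $E'_G$, which restricts to $F$ on tori. By Lemma \ref{lem:inner}, the map $F'_U(X)\to\pi_*F_{T_U}(X)$ lands in $F_U(X)$. By (G3) and faithful flatness it is an isomorphism onto $F_U(X)$. It commutes with diagonal homomorphisms.

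For an embedding $\rho:G\to U$, axioms (G1) and (G2) now identify $E'_G$ with $E_\rho$ and $F'_G$ with $F_\rho$. These identifications commute with squares, and hence with all homomorphisms by \eqref{eq:zigzag}. They are natural in $F'$. So the construction is inverse to restriction.
\end{proof}

We finish by comparing the result over $\C$ with the descriptions in (1.4.6) and (1.11) of \cite{GKV}.

\begin{proposition}\label{prop:complex}
Let $R=\C$, and fix an isomorphism of Lie groups $E(\C)\cong\bT^2$.
\begin{enumerate}
\item[(a)] For every $G$, the closed points of $E_G$ correspond to conjugacy classes of commuting pairs in $G$.
\item[(b)] Let $G$ be connected with torsion free fundamental group, maximal torus $T$ and Weyl group $W$. Then $E_G=E_T/W$, and $F_G(X)$ is the sheaf of $W$-invariants in the direct image of $F_T(X)$. Thus $F_G$ is Grojnowski's theory.
\end{enumerate}
\end{proposition}

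\begin{proof}
The underlying theory is periodic cohomology with complex coefficients. Embed $G$ in $U$. A closed point $x\in E_{T_U}$ is a pair of elements of $T_U$, and $A=T_U(x)$ is the closed subgroup which they generate.

(a) The points of $E_G$ over $\pi(x)$ are the maximal ideals of $B^0_x(U/G_+)$. These correspond to the components of $(U/G)^A$. The centraliser of $A$ in $U$ is connected. Its orbits on $(U/G)^A$ are open, since taking $A$-invariants of tangent spaces is exact. So the components are these orbits. The map $uG\mapsto u^{-1}xu$ identifies them with the $G$-conjugacy classes of pairs in $G$ which are conjugate to $x$ in $U$.

(b) By (G2), the direct image of $F_T(X)$ is $F_G(G/T_+\wedge X)$. By Lemma \ref{lem:inner}, the usual action of $W$ corresponds to its action on $G/T$. We must show that $F_G(X)\to F_G(G/T_+\wedge X)^W$ is an isomorphism, and we may take $X=G/K_+$.

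Put $Y=U/K$ and $Y'=U\times_K(G/T)$. After pushing forward to $E_U$, pulling back to $E_{T_U}$ and completing at $x$, the map becomes $B_x(Y_+)\to B_x(Y'_+)^W$. The map $(Y')^A/W\to Y^A$ is a proper submersion, and its fibre over $uK$ is the space of maximal tori of $G$ containing $u^{-1}Au$. Since $\pi_1G$ is torsion free, any two commuting elements of $G$ lie in a maximal torus \cite{Bo}. So the fibre is nonempty, and it is the space of all maximal tori in the identity component of the centraliser of $u^{-1}Au$. This space has the rational cohomology of a point. Hence $(Y')^A/W\to Y^A$ induces an isomorphism in Borel cohomology, which proves the claim. The case $X=S^0$ gives $E_G=E_T/W$.
\end{proof}

\end{document}
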